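\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\fm}{\mathfrak m}
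\newcommand{\dd}{\mathrm d}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title{Hodge-theoretic mirror symmetry for Clarke pairs with discrete torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quantum connection of a toric Landau--Ginzburg stack is isomorphic to the Gauss--Manin connection of its Clarke mirror. The isomorphism is defined on all of orbifold twisted cohomology, and it exchanges the filtration by degree with the irregular Hodge filtration. We also extend Clarke duality, and with it the Batyrev--Borisov construction, to orbifolds with discrete torsion, and we prove the theorem in that generality. Taking ranks recovers the Hodge number duality of Harder and Lee and the one conjectured by Hosono, Lee, Lian, and Yau. The main tool is a Cartan model for twisted de Rham cohomology which is functorial for correspondences.
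\end{abstract}
\maketitle

\section{Introduction}

\subsection{Clarke pairs and their two connections}
Let $N$ and $M$ be dual lattices of rank $d$, and let $A\subset N$ and $B\subset M$ be finite sets with $\langle b,a\rangle\ge0$ for all $a\in A$, $b\in B$. We work over $\CC$. A suitable triangulation of $\Conv(A\cup0)$ defines a toric Deligne--Mumford stack $\X$, on which $W=\sum_{b\in B}f_bx^b$ is a regular function. Exchanging $A$ and $B$ gives a second Landau--Ginzburg (LG) model $(\check\X,\check W)$, the \emph{Clarke mirror} of the first \cite{Cl,HL1}. This construction contains those of Batyrev--Borisov, Berglund--H\"ubsch and Givental. Harder and Lee \cite{HL1} proved that the orbifold irregular Hodge numbers satisfy
\begin{equation}\label{e:HL}
h^{\lambda,\mu}_\orb(\X,W)=h_\orb^{d-\lambda,\mu}(\check\X,\check W).
\end{equation}
In \cite{HL2} they combined several instances of \eqref{e:HL} to obtain Hodge number duality for the singular Calabi--Yau double covers of Hosono, Lee, Lian, and Yau \cite{HLLY}.

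Mirror symmetry predicts much more than an equality of dimensions. The orbifold twisted de Rham cohomology $H^*=H^*_\orb(\X,W)$ carries two connections. Varying the coefficients $f_b$ gives the Gauss--Manin connection. On the other hand, $W$ is constant on every complete curve in $\X$. The Gromov--Witten correspondences of $\X$ therefore act on $H^*$, and define a quantum connection in the K\"ahler parameters. This is the A-model of an LG model in the spirit of Katzarkov--Kontsevich--Pantev \cite{KKP}, in the form used in \cite[\S5]{COZZ}. Each connection has its own Hodge filtration. These are the increasing filtrations
\begin{equation}\label{e:filt}
\sA_c=\bigoplus_{k\le 2c}H^k,\qquad \sB_c=\bigoplus_kF_\irr^{(k+d)/2-c}H^k\qquad(c\in\QQ),
\end{equation}
where $F_\irr$ is Yu's irregular Hodge filtration \cite{Yu}. Hodge-theoretic mirror symmetry predicts that Clarke duality exchanges the two structures. For general Clarke pairs this problem is described in \cite[\S1.1]{HL1} as seemingly beyond reach. Our first main result solves it at the level of filtered connections.

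\begin{theorem}[Theorem \ref{t:main} with $\omega=0$]\label{t:intro1}
For every stacky Clarke mirror pair there is an isomorphism
\[
H^*_\orb(\X,W)\cong H^*_\orb(\check\X,\check W)
\]
over the formal neighborhood of the point of large radius and large complex structure. After the explicit mirror maps, it identifies the quantum connection of either model with the Gauss--Manin connection of the other. It exchanges the filtrations $\sA$ and $\sB$. Both sides are expansions of a single algebraic connection, which does not depend on the triangulations.
\end{theorem}

We impose no Calabi--Yau, Gorenstein or unimodularity condition, and the critical locus of $W$ need not be compact. In particular, the theorem covers the LG models of the singular varieties in the extremal transitions of \cite[\S5]{HL2}. Equation \eqref{e:HL} compares the ranks of the graded pieces of the two filtrations.

When $W=0$, Theorem \ref{t:intro1} is the mirror theorem for weak Fano toric stacks. Its equivariant form, due to Coates, Corti, Iritani, and Tseng \cite{CCIT}, is the only enumerative input in our proof. For toric complete intersections, quantum and Gauss--Manin connections have been compared on the classes restricted from the ambient space \cite{Gi,Ir,RS}. For many Batyrev hypersurfaces there is another route through homological mirror symmetry \cite{GHHPS,GPS}. The difficulty in general is that $W$ is not torus invariant, so localization does not apply to $H^*$, and the classes in $H^*$ need not come from the cohomology of $\X$.

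\subsection{Discrete torsion}
An orbifold by a finite abelian group $G$ can be twisted by \emph{discrete torsion}, that is, by an alternating form $\omega:G\times G\to\QQ/\ZZ$ \cite{VW,Ru}. In the sector of $\gamma\in G$ one then keeps the eigenspace with character $\omega(\gamma,-)$ in place of the invariants. Kreuzer and Skarke \cite{KS} extended the Berglund--H\"ubsch construction to this setting by arguments from conformal field theory. They left open how discrete torsion should enter the toric mirror construction. Our second main result answers this question.

Let $\omega$ be an alternating $\QQ/\ZZ$-valued form on $N/\langle A\rangle$, and let $N_\omega\subset N$ be its radical. Then $\X=[\X^0/G]$, where $\X^0$ is the toric stack for the lattice $N_\omega$, and $\omega$ is nondegenerate on $G=N/N_\omega$.

\begin{theorem}[Theorem \ref{t:main}]\label{t:intro2}
The mirror of $(\X,W,\omega)$ is the Clarke mirror of $(\X^0,W)$, equipped with the discrete torsion given by the inverse form on the character group of $G$. This duality is an involution, and Theorem \ref{t:intro1} holds for it.
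\end{theorem}

\subsection{Applications to Calabi--Yau varieties}
The Cayley trick turns Theorem \ref{t:intro2} into an extension of the theorem of Batyrev and Borisov \cite{BB}.

\begin{theorem}[Theorem \ref{t:CY}]
Let $\Y$ be an $n$-dimensional Calabi--Yau complete intersection orbifold defined by a nef partition, with toric discrete torsion $\omega$. The dual nef partition, in a modified lattice, defines a pair $(\check\Y,\check\omega)$ with
\[
h_\orb^{p,q}(\Y;\omega)=h_\orb^{n-p,q}(\check\Y;\check\omega).
\]
\end{theorem}

Our isomorphism matches twisted sectors on one side with eigenspaces on the other. As a result, the duality for the double covers of \cite{HLLY} follows from one summand of one Clarke pair (Corollary \ref{c:HLLY}).

The proof of the main theorem has three parts. Section \ref{s:complex} constructs a complex $K$ with two connections which is visibly symmetric in $A$ and $B$. It descends from the double Koszul complex of Borisov and Mavlyutov \cite{BM}. For reflexive Gorenstein cones, Borisov \cite{Bo} modified that complex so that it carries either one of the two connections. Wang \cite{Wa} recently used such a complex to compute orbifold irregular Hodge numbers. Section \ref{s:cartan} contains the main new step: it recovers $H^*_\orb(\X,W)$, \emph{together with the action of all correspondences}, from the equivariant cohomology of $\X$. Section \ref{s:proof} combines these results with \cite{CCIT}.

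\begin{remark}
We do not treat Betti lattices or pairings. For a complete intersection, our quantum connection is that of its Cayley LG model. On ambient classes it is related to the quantum connection of the complete intersection by quantum Serre duality \cite{IMM}. We neither use nor extend that comparison.
\end{remark}

\section{Clarke mirror pairs with discrete torsion}\label{s:setup}

This section defines the duality and the two connections, and states the main theorem. We refer to \cite{BCS} for toric stacks.

\subsection{The duality}
Let $A\subset N\setminus0$ be finite. A simplicial quasiprojective stacky fan $\Sigma$ is \emph{adapted} to $A$ if its set of generators $\Sigma[1]$ is contained in $A$ and
\[
\bigcup_{\sigma\in\Sigma}\Conv(\sigma[1]\cup0)=\Conv(A\cup0).
\]
Its support is then $C=\operatorname{Cone}(A)$. For $n\in C$, let $\sigma(n)$ be the smallest cone containing $n$. Write $n=\sum_a\Psi_a(n)a$, where $\Psi(n)\in\RR^A_{\ge0}$ is supported on the generators of $\sigma(n)$, and put $|n|=\sum_a\Psi_a(n)$. The function $|\cdot|$ is convex, and $|n|\le1$ exactly on $\Conv(A\cup0)$.

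\begin{defn}
A \emph{Clarke datum with discrete torsion} consists of
\begin{enumerate}
\item finite sets $A\subset N\setminus0$ and $B\subset M\setminus0$ with $\langle B,A\rangle\ge0$;
\item fans $\Sigma$ and $\check\Sigma$ adapted to $A$ and $B$;
\item an alternating bilinear form $\omega:N\times N\to\QQ/\ZZ$ with $\omega(A,N)=0$.
\end{enumerate}
\end{defn}

The Clarke dual pairs of \cite{HL1,HL2} are the case $A=\Sigma[1]$, $B=\check\Sigma[1]$, $\omega=0$. We write $\check C=\operatorname{Cone}(B)$, and define $\Psi(m)\in\RR^B$ and $|m|$ for $m\in\check C$ using $\check\Sigma$. Consider the lattice
\[
\Lambda=\{(n,m)\in N\times M_\QQ\mid \langle m,n'\rangle\equiv\omega(n,n')\bmod\ZZ\ \text{ for all }n'\in N\}.
\]
It projects onto $N$, and $\langle m,n\rangle\in\ZZ$ on it. Let $\check N\supset M$ be its image in $M_\QQ$. For $(n,m)\in\Lambda$ and $m'\in\check N$, put $\check\omega(m,m')=\langle m',n\rangle\bmod\ZZ$.

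\begin{lemma}\label{l:dual}
The dual lattice of $\check N$ is the radical $N_\omega$. The tuple $(\check N,B,A,\check\Sigma,\Sigma,\check\omega)$ is a Clarke datum with discrete torsion. Its associated lattice is $\Lambda$ with the two factors exchanged, so the construction is an involution.
\end{lemma}
\begin{proof}
An element $n'$ is integral on $\check N$ if and only if $n'\in N$ and $\omega(N,n')=0$. This proves the first claim, and shows that $A$ lies in the dual of $\check N$. The elements $n$ with $(n,m)\in\Lambda$ form one coset of $N_\omega$. Hence $\check\omega$ is well defined, and this coset is exactly the set of $n\in N_\QQ$ representing $\check\omega(m,-)$. That identifies the associated lattice. The form $\check\omega$ is alternating because $\langle m,n\rangle\in\ZZ$ on $\Lambda$. It kills $B$ because $(0,b)\in\Lambda$.
\end{proof}

Let $\X$ be the toric stack of $(N,\Sigma)$ and $\check\X$ that of $(\check N,\check\Sigma)$. A check will always denote the object attached to the dual datum.

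\subsection{Parameters}
Fix $\ell>0$ such that $\ell\Psi$ is integral on $N\cap C$ and on $\check N\cap\check C$. Consider the relations $\delta\in\QQ^A$, $\sum\delta_aa=0$, whose negative entries are indexed by generators of a single cone of $\Sigma$. Let $\sP$ be the intersection of $\frac1\ell\ZZ^A$ with the cone they generate. This cone spans the space of all relations. It is the sum of the Mori cone of $\X$ and the rays through $e_a-\Psi(a)$ for $a\notin\Sigma[1]$. Convexity of $|\cdot|$ gives
\begin{equation}\label{e:nef}
|\delta|:=\textstyle\sum_a\delta_a\ge0\qquad(\delta\in\sP).
\end{equation}
There is also a vector $\xi\in\QQ^A$ which is positive on $\sP\setminus0$. To get one, take the values on $A$ of a strictly convex support function, and add $1$ at the points outside $\Sigma[1]$.

We write $q^\delta$ for the monomials of $R=\CC[\sP\oplus\check\sP]$. For $\rho\in A\sqcup B$, let $\theta_\rho$ be the derivation with $\theta_\rho q^\delta=\delta_\rho q^\delta$. Let $\fm\subset R$ be the ideal spanned by the nonconstant monomials, and let $S$ be the $\fm$-adic completion of $R$. The monoid $\sP$ gives the K\"ahler parameters of $\X$, and $\check\sP$ gives the coefficients of its potential. Precisely, let $s:\operatorname{span}(B)\to\RR^B$ be the linear map which agrees with $\Psi$ on a fixed maximal cone of $\check\Sigma$, and set
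\[
W=\sum_{b\in B}f_bx^b,\qquad f_b=q^{e_b-s(b)}.
\]
Up to the torus action, every potential with exponent set $B$ occurs in this family. We regard $W$ as defined over the fraction field $\Bbbk$ of $\CC[\check\sP]$. Let $\cO\subset\Bbbk$ be the local ring at the origin.

\subsection{Twisted cohomology}
Suppose first that $\omega=0$. The components of the inertia stack $I\X$ are indexed by the \emph{box elements}, the $v\in N\cap C$ with all $\Psi_a(v)<1$. The component $\X_v$ is the closed toric substack $V(\sigma(v))$, and its age is $|v|$. Put
\[
H^k_\orb(\X,W)=\bigoplus_v\mathbb H^{k-2|v|}\bigl(\X_v,(\Omega^\bullet\otimes\Bbbk,\dd+\dd W)\bigr).
\]
The Gauss--Manin connection is $\nabla^{\mathrm{GM}}_b=\theta_b+\theta_b(W)$ for $b\in B$. Take a nondegenerate orbifold compactification of $\X_v$ with boundary $D_\infty$ and pole divisor $P$. Then $F_\irr^\lambda$ is the image of the hypercohomology of the complex with terms
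\[
\Omega^i(\log D_\infty)(\lfloor(i-\lambda)P\rfloor)\quad\text{for }i\ge\lambda,\qquad 0\quad\text{for }i<\lambda;
\]
see \cite{Yu,CY} and \cite[\S3]{HL1}. On $H_\orb$ the index $\lambda$ is increased by $|v|$. The group of torus elements preserving $W$ acts on each sector. Thus $H_\orb$ is graded by $N/\langle A\rangle\oplus M/\langle B\rangle$, where the first component records $v$ and the second records the character.

For general $\omega$ and $\gamma\in G=N/N_\omega$, let $N_\gamma\subset N$ be the preimage of the cyclic group $\langle\gamma\rangle$. Let $\X^\gamma$ be the toric stack of $(N_\gamma,\Sigma)$. The form $\omega$ vanishes on $N_\gamma$, so the elements $(n,m)\in\Lambda$ with $n\in\gamma$ form a subset $\Lambda_\gamma$ of $N_\gamma\oplus N_\gamma^*$. Define
\begin{equation}\label{e:state}
H^*_\orb(\X,W;\omega)=\bigoplus_{\gamma\in G}H^*_\orb(\X^\gamma,W)_{\Lambda_\gamma},
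\end{equation}
where the subscript selects the graded pieces lying in $\Lambda_\gamma$. This space is graded by $\Lambda/\langle A,B\rangle$. It agrees with the usual definition \cite{VW,Ru}. Indeed, for $v\in\gamma$ the coarse space of $\X^\gamma_v$ is the stratum of $\sigma(v)$ in the coarse space of $\X^0$, and \eqref{e:state} keeps the part of its cohomology on which $G$ acts by $\omega(\gamma,-)$. We define $\sA$ and $\sB$ by \eqref{e:filt}, and put $h_\orb^{\lambda,\mu}=\dim\operatorname{gr}^\lambda_{F_\irr}H_\orb^{\lambda+\mu}$.

\subsection{The quantum connection}
Again suppose first that $\omega=0$. Let $T=N\otimes\CC^*$ and $X_0=\operatorname{Spec}\CC[C^\vee\cap M]$. The map $\X\to X_0$ is proper, and $W$ is pulled back from $X_0$. A \emph{correspondence} will mean a Chow class on $I\X\times_{X_0}I\X$. It defines a graded endomorphism of the direct image on $X_0$ of the trivial connection on $I\X$, so it acts on $H_\orb(\X,W)$. The class of an integral closed substack acts by $p_{2*}p_1^*$, where $p_1,p_2$ are the projections from a resolution. We suppress Tate twists, which only rescale each cohomology group by a constant.

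A stable map to $\X$ lands in a fiber over $X_0$. Quantum multiplication by an algebraic class $\alpha$, at an algebraic parameter $\tau$, is therefore a series of correspondences:
\[
\alpha\star_\tau=\sum_{\beta,j}\frac{q^\beta}{j!}\,(\ev_1,\ev_2)_*\Bigl(\ev_3^*\alpha\prod_{i=4}^{j+3}\ev_i^*\tau\cap[\overline{\mathcal M}_{0,j+3}(\X,\beta)]^{\mathrm{vir}}\Bigr).
\]
Here the usual orbifold multiplicities, and the inversion of the band at the second marking, are understood.

The equivariant orbifold cohomology $H_T=H^*_{T,\orb}(\X)$ has a basis $\phi_n$ indexed by $n\in N\cap C$ \cite[\S2.3]{CCIT}. Let $u_a$ be the equivariant divisor class for $a\in\Sigma[1]$, and put $u_a=0$ for the other $a\in A$. Then $\phi_n=\prod u_a^{\lfloor\Psi_a(n)\rfloor}\mathbf 1_v$, where $v=n-\sum\lfloor\Psi_a(n)\rfloor a$ is the \emph{box part} of $n$. A character $\chi\in M$ acts as $\sum\langle\chi,a\rangle u_a$. Define
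\begin{equation}\label{e:I}
I_n=\sum_\kappa q^{\kappa+\Psi(n)}\prod_{a\in A}\frac{\prod_{c\le0,\ c\in\kappa_a+\ZZ}(u_a+cz)}{\prod_{c\le\kappa_a,\ c\in\kappa_a+\ZZ}(u_a+cz)}\ \mathbf 1_{v(\kappa)},\qquad v(\kappa)=n+\sum_a\lceil\kappa_a\rceil a .
\end{equation}
The sum is over those $\kappa\in\QQ^A$ with $n+\sum\kappa_aa=0$ such that $\kappa_a\in\ZZ_{\ge0}$ for $a\notin\Sigma[1]$, and such that the $a$ with $\kappa_a\notin\ZZ$ generate a cone of $\Sigma$.

The \emph{mirror map} $\tau$ is the coefficient of $z^{-1}$ in $I_0$. Passing to non-equivariant classes, we define the \emph{quantum connection} on $H_\orb(\X,W)[[\sP]]$ by
\begin{equation}\label{e:qc}
\nabla^{\mathrm{qu}}_a=\theta_a+(u_a+\theta_a\tau)\star_\tau\qquad(a\in A).
\end{equation}
This is the pullback of the Dubrovin connection by the mirror map, at $z=1$. The variable $z$ can be restored by homogeneity.

Suppose a stable map of class $\beta$ has its markings in the sectors $v_i$. Orbifold Riemann--Roch gives $u_a\cdot\beta\equiv\sum_i\Psi_a(v_i)$ modulo $\ZZ$, and hence $\sum v_i\in\langle A\rangle$. The class $\tau$ only involves sectors in $\langle A\rangle$, and the correspondences are $T$-invariant. Therefore $\nabla^{\mathrm{qu}}$ preserves the grading by $N/\langle A\rangle\oplus M/\langle B\rangle$.

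For general $\omega$, we give each summand of \eqref{e:state} the quantum connection of $\X^\gamma$. The formula for $\tau$ is the same for all $\gamma$. No phases appear, because a genus zero curve with monodromy $\gamma^{\pm1}\in G$ at two markings, and none elsewhere, lifts to $\X^\gamma$, where $\omega$ is trivial.

\subsection{Statement of the main theorem}

\begin{theorem}\label{t:main}
Fix a Clarke datum with discrete torsion.
\begin{enumerate}
\item The space $H_\orb(\X,W;\omega)$ has a free $\cO$-lattice $\cH$ on which $\nabla^{\mathrm{GM}}$ has logarithmic poles with nilpotent residues, that is, a canonical extension. The coefficients of $\nabla^{\mathrm{qu}}$ preserve $\cH$, and $\cH$ has a basis adapted to both $\sA$ and $\sB$.
\item There is an $S$-linear isomorphism $\cH\otimes_\cO S\cong\check\cH\otimes_{\check\cO}S$ which preserves the grading by $\Lambda/\langle A,B\rangle$, and under which
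\[
\nabla^{\mathrm{qu}}_a=\check\nabla^{\mathrm{GM}}_a\ \ (a\in A),\qquad \nabla^{\mathrm{GM}}_b=\check\nabla^{\mathrm{qu}}_b\ \ (b\in B),\qquad \sA_\bullet=\check\sB_\bullet,\qquad\sB_\bullet=\check\sA_\bullet.
\]
\item Both sides are the completion of a free $R_\fm$-module of finite rank with a flat logarithmic connection and two filtrations. For a common choice of $\ell$, its generic fiber is independent of $\Sigma$ and $\check\Sigma$.
\end{enumerate}
\end{theorem}

Part (3) is a wall-crossing statement. The quantum connections of all phases, geometric or Landau--Ginzburg, are expansions of one algebraic connection at different boundary points.

A class of type $(\lambda,\mu)$ has $\sA$-degree $(\lambda+\mu)/2$ and $\sB$-degree $(d-\lambda+\mu)/2$. Part (2) therefore gives the following.

\begin{corollary}\label{c:numbers}
We have $h^{\lambda,\mu}_\orb(\X,W;\omega)=h^{d-\lambda,\mu}_\orb(\check\X,\check W;\check\omega)$. The equality holds separately for each element of $\Lambda/\langle A,B\rangle$.
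\end{corollary}

\section{A self-mirror complex}\label{s:complex}

In this section we construct the module in Theorem \ref{t:main}(3). The arguments are purely algebraic.

\subsection{Definition of the complex}
Regard $A\sqcup B$ as a subset of $\Lambda$, and put
\[
\Lambda^+=\{(n,m)\in\Lambda\mid n\in C,\ m\in\check C,\ \langle m,n\rangle=0\}.
\]
For $\eta=(n,m)\in\Lambda^+$, let $\Psi(\eta)=(\Psi(n),\Psi(m))\in\QQ^{A\sqcup B}$. On the free $R$-module with basis $[\eta]$, $\eta\in\Lambda^+$, define for $\rho\in A\sqcup B$
\[
x_\rho[\eta]=q^{e_\rho+\Psi(\eta)-\Psi(\eta+\rho)}[\eta+\rho],\qquad \nabla_\rho=\theta_\rho+\Psi_\rho+x_\rho .
\]
Here $x_\rho$ is $R$-linear, $[\eta']=0$ for $\eta'\notin\Lambda^+$, and $\Psi_\rho$ multiplies $[\eta]$ by $\Psi_\rho(\eta)$. The exponent of $q$ lies in $\sP\oplus\check\sP$ by the definition of these monoids. If we write $y^{\delta+\Psi(\eta)}$ for $q^\delta[\eta]$, then
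\begin{equation}\label{e:y}
\nabla_\rho=y_\rho\frac{\partial}{\partial y_\rho}+y_\rho .
\end{equation}
In particular the $\nabla_\rho$ commute.

Let $\psi(n,m)=\iota_n+m\wedge$ act on $\ext M_\CC$. This is the spinor module for the symmetric form $((n,m),(n',m'))=\langle m,n'\rangle+\langle m',n\rangle$. We set
\[
K=\bigoplus_{\eta\in\Lambda^+}R\,[\eta]\otimes\ext M_\CC,\qquad D=\sum_{\rho\in A\sqcup B}\psi(\rho)\nabla_\rho .
\]
Since $\sum\delta_\rho\rho=0$ for every exponent $\delta$, the operator $D$ is $R$-linear. On the summand of $\eta$ it equals $\psi(\eta)+\sum\psi(\rho)x_\rho$. It commutes with every $\nabla_\rho$, and for $w\in\Lambda_\CC$ we have
\begin{equation}\label{e:homotopy}
D\psi(w)+\psi(w)D=\sum_\rho(\rho,w)\nabla_\rho .
\end{equation}

\begin{lemma}
We have $D^2=0$.
\end{lemma}
\begin{proof}
The Clifford relations give $D^2=\sum_{a,b}\langle b,a\rangle\nabla_a\nabla_b$. On $[\eta]$, with $\eta=(n,m)$, this is
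\[
\langle m,n\rangle+\sum_a\langle m,a\rangle x_a+\sum_b\langle b,n\rangle x_b+\sum_{a,b}\langle b,a\rangle x_ax_b .
\]
All the pairings are nonnegative. If a coefficient is positive, the corresponding shift of $\eta$ lies outside $\Lambda^+$. Thus every term vanishes.
\end{proof}

Give $[n,m]\otimes\ext^pM_\CC$ the bidegree $\bigl(|n|+\frac p2,\ |m|+\frac{d-p}2\bigr)$, and place $R$ in bidegree zero. Let $\sA$ and $\sB$ be the increasing filtrations by the two components. By convexity, $D$ raises each of them by at most $\frac12$. A class in $H(K)=\ker D/\operatorname{im}D$ lies in $\sA_c$ or $\sB_c$ if it has a representative there.

The spinor module is unique, so there is a Clifford-linear isomorphism $\ext M_\CC\cong\ext N_\CC$. It sends $\ext^p$ to $\ext^{d-p}$. Together with Lemma \ref{l:dual}, this gives the symmetry we need.

\begin{lemma}\label{l:sym}
The complexes $K$ and $\check K$ are isomorphic. The isomorphism commutes with all $\nabla_\rho$, preserves the grading by $\Lambda/\langle A,B\rangle$, and exchanges $\sA$ with $\sB$. \qed
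\end{lemma}

\subsection{Freeness and degeneration}

\begin{proposition}\label{p:free}
There are a finite-dimensional bigraded vector space $U$ and $R_\fm$-linear maps $i:U\otimes R_\fm\to K_\fm$, $\pi:K_\fm\to U\otimes R_\fm$ and $h:K_\fm\to K_\fm$ such that
\[
Di=0,\qquad \pi D=0,\qquad \pi i=1,\qquad 1-i\pi=Dh+hD.
\]
The maps $i$ and $\pi$ preserve both filtrations, and $h$ lowers both by $\frac12$. The $\nabla_\rho$ act nilpotently on $H(K/\fm K)$.
\end{proposition}

In particular $H(K_\fm)$ is free. It commutes with arbitrary base change, and so do its filtrations.

\begin{proof}
Write $K=K_0\otimes R$, where $K_0=\bigoplus\CC[\eta]\otimes\ext M_\CC$. Let $\bar x_\rho$ be the reduction of $x_\rho$ modulo $\fm$. It sends $[\eta]$ to $[\eta+\rho]$ if $\Psi(\eta+\rho)=\Psi(\eta)+e_\rho$, and to zero otherwise. The operator $D_0=\sum\psi(\rho)\bar x_\rho$ has bidegree $(\frac12,\frac12)$. It is the leading part of $D$ modulo $\fm$, so $D_0^2=0$. Let $\operatorname{supp}\eta$ be the set of $\rho$ with $\Psi_\rho(\eta)>0$. Its elements are linearly independent and span an isotropic subspace.

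\smallskip\noindent\emph{Step 1: a finite subcomplex.}
Let $E\subset K_0$ be spanned by the elements $[\eta]\otimes e$ such that all $\Psi_\rho(\eta)\le1$, and $\psi(\rho)e=0$ for all $\rho\in\operatorname{supp}\eta$. This space is finite-dimensional. On such an element, only the terms of $D_0$ with $\rho\notin\operatorname{supp}\eta$ survive. Each surviving term adds $\rho$ to the support with coefficient one, and $\psi(\rho)e$ is killed by the enlarged support. Hence $E$ is a subcomplex.

Filter $E$ and $K_0$ by the size of the support. The associated graded of $K_0$ is a sum of Koszul complexes
\[
\Bigl(\CC[\bar x_\rho:\rho\in\operatorname{supp}\eta]\,[\eta]\otimes\ext M_\CC,\ \sum_{\rho\in\operatorname{supp}\eta}\psi(\rho)\bar x_\rho\Bigr),
\]
one for each $\eta$ with all $\Psi_\rho(\eta)\le1$. The spinor module is free over the exterior algebra on these $\psi(\rho)$. The cohomology is therefore $[\eta]\otimes\bigcap\ker\psi(\rho)$, and $E\to K_0$ is a quasi-isomorphism.

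Put $U=H(K_0,D_0)$. Choose a bihomogeneous contraction $(i_0,\pi_0,h_0)$ of $(K_0,D_0)$ onto $U$, with $h_0i_0=0$, $\pi_0h_0=0$, $h_0^2=0$ and $i_0(U)\subset E$.

\smallskip\noindent\emph{Step 2: perturbation.}
Put $D_1=D-D_0$. The operators $h_0D_1$ and $D_1h_0$ preserve each $\sA_c\cap\sB_{c'}$, which is free of finite rank. Modulo $\fm$ we have $D_1=\psi(\eta)$, so both operators lower the sum of the two degrees by one. Hence $1+h_0D_1$ and $1+D_1h_0$ are invertible on each of these pieces over $R_\fm$. The perturbation lemma \cite{Cr} gives a contraction
\[
i=(1+h_0D_1)^{-1}i_0,\qquad\pi=\pi_0(1+D_1h_0)^{-1},\qquad h=(1+h_0D_1)^{-1}h_0
\]
of $(K_\fm,D)$ onto $(U\otimes R_\fm,D')$, where $D'=\pi D_1i_0$. Since $\psi(\eta)$ vanishes on $E$, we have $D'\equiv0$ modulo $\fm$. It remains to prove the nilpotence statement and that $D'=0$.

\smallskip\noindent\emph{Step 3: residues.}
The operators $D$ and $\nabla_\rho$ on $K/\fm K$ preserve the finite filtration by the size of the support. Consider the part of the associated graded with a fixed support $Z$. There $\nabla_\rho=0$ for $\rho\notin Z$. Since $Z$ is linearly independent, \eqref{e:homotopy} shows that the remaining $\nabla_\rho$ are null-homotopic. Thus all $\nabla_\rho$ are nilpotent on $H(K/\fm K)=U$.

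\smallskip\noindent\emph{Step 4: vanishing of $D'$.}
We argue as for Steenbrink's local freeness theorem \cite{St}. Choose $\xi\in\QQ^{A\sqcup B}$ positive on the nonzero elements of $\sP\oplus\check\sP$. The operator $\pi(\sum\xi_\rho\nabla_\rho)i$ commutes with $D'$. It has the form $\sum\xi_\rho\theta_\rho+\Gamma$ for a matrix $\Gamma$ over $R_\fm$, and $\Gamma(0)$ is nilpotent by Step 3. Suppose that $D'=\sum D'_\delta q^\delta$ is nonzero. Choose $\delta$ with $D'_\delta\neq0$ and $\xi\cdot\delta$ minimal. Then
\[
(\xi\cdot\delta)D'_\delta+[\Gamma(0),D'_\delta]=0.
\]
Step 2 gives $\xi\cdot\delta>0$, while $[\Gamma(0),-]$ is nilpotent. This is a contradiction.
\end{proof}

\section{Twisted de Rham cohomology and correspondences}\label{s:cartan}

Throughout this section $\omega=0$. We express $H_\orb(\X,W)$ in terms of $H_T$, compatibly with correspondences.

\subsection{Statement of the comparison}
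For $m\in C^\vee\cap M$, let $J_m\subset H_T$ be the span of the $\phi_n$ with $\langle m,n\rangle>0$. It is the kernel of restriction to the open substack $\{x^m\ne0\}$. This substack is pulled back from $X_0$, so every $T$-equivariant correspondence preserves $J_m$. Choose dual bases $\chi_1,\dots,\chi_d$ of $M$ and $n_1,\dots,n_d$ of $N$, and define
\[
L=\bigoplus_{m\in\check C\cap M}(H_T/J_m)\,x^m\otimes\ext M_\CC\otimes\Bbbk,\qquad
D_L=m\wedge{}+\sum_bf_bx^b\,b\wedge{}+\sum_l\chi_l\,\iota_{n_l}.
\]
Here $\chi_l$ acts on $H_T$, and $x^b$ acts through the surjection $H_T/J_m\to H_T/J_{m+b}$. We give $\phi_nx^m\otimes\ext^pM_\CC$ the \emph{degree} $2|n|+p$ and the \emph{level} $|n|+p-|m|$. Let $F^\lambda L$ be the subcomplex spanned by the elements of level at least $\lambda$.

\begin{proposition}\label{p:cartan}
There is an isomorphism $H^*(L)\cong H^*_\orb(\X,W)$ which respects degrees and the grading by $N/\langle A\rangle\oplus M/\langle B\rangle$. It has the following properties.
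\begin{enumerate}
\item The operator $\nabla^{\mathrm{GM}}_b$ is induced by $\theta_b+\theta_b(W)$.
\item Let $c$ be a $T$-equivariant correspondence. The action of its non-equivariant class on $H_\orb(\X,W)$ is induced by the action of $c$ on the quotients $H_T/J_m$.
\item The subspace $F^\lambda_\irr$ is the image of $H^*(F^\lambda L)$.
\end{enumerate}
\end{proposition}

\subsection{A Cartan model}
Fix a sector $\X_v$, and ignore the shift by its age until the end. Let $T_c\subset T$ be the compact torus. Let $\cC=\bigoplus\cC^{i,j}$ be any of the following, tensored with $\Bbbk$:
\begin{itemize}
\item the \v Cech complex of $\Omega^\bullet_{\X_v}$ for a cover by toric charts;
\item the span of the $T_c$-eigenvectors among smooth forms;
\item the span of the $T_c$-eigenvectors among currents.
\end{itemize}
Write the differential as $\partial+\bar\partial$. In the first case $\bar\partial$ is the \v Cech differential.

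In all three cases the $\bar\partial$-cohomology is the algebraic group $H^j(\X_v,\Omega^i)\otimes\Bbbk$. Indeed, the direct images on $X_0$ are equivariant coherent sheaves, and relative GAGA applies to them. Take an equivariant presentation and project to a weight. The claim then reduces to the fact that a holomorphic function of weight $m$ on $X_0$ is a multiple of $x^m$. Consequently $\dd_W=\partial+\bar\partial+\dd W$ computes twisted de Rham cohomology in each case. The three complexes are linked by the usual maps, through the \v Cech--Dolbeault complex, and these commute with all the operators below.

Let $\jmath_l$ be contraction with the holomorphic vector field defined by $n_l$. Put $\mathcal L_l=\dd_W\jmath_l+\jmath_l\dd_W$. This is the Lie derivative plus multiplication by $\sum_b\langle b,n_l\rangle f_bx^b$, and it commutes with every $\jmath_{l'}$. Consider
\[
\cD=\cC\otimes\Sym M_\CC\otimes\ext M_\CC .
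\]
Write $\chi_l$ for the generators of the symmetric algebra, of degree two, and $\epsilon_l$ for those of the exterior algebra, of degree one. Let $\dd_K=\sum\chi_l\,\partial/\partial\epsilon_l$. Since the Koszul complex resolves $\CC$, setting $\chi=\epsilon=0$ is a quasi-isomorphism $(\cD,\dd_W+\dd_K)\to(\cC,\dd_W)$. As in \cite{Ka}, we conjugate by $\exp(\sum\epsilon_l\jmath_l)$. This does not change the map to $\cC$, and it turns the differential into
\begin{equation}\label{e:three}
\Bigl(\bar\partial-\sum_l\chi_l\jmath_l\Bigr)+\Bigl(\sum_l\epsilon_l\mathcal L_l+\dd_K\Bigr)+\bigl(\partial+\dd W\bigr).
\end{equation}
The three brackets change $j-i$ by $1$, $0$ and $-1$ respectively.

Let $\cE$ be the cohomology of $\cC\otimes\Sym M_\CC$ for the first bracket. It consists of the functions on the zero scheme of the torus action, as in \cite{CL,HR}.

\begin{lemma}\label{l:zero}
The space $\cE$ is concentrated in $j-i=0$. It has a basis $\phi_nx^m$, where $n$ has box part $v$, $m\in C^\vee\cap M$ and $\langle m,n\rangle=0$.
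\end{lemma}
\begin{proof}
The space $\cE$ is the hypercohomology of $(\Omega^\bullet\otimes\Sym M_\CC,-\sum\chi_l\jmath_l)$, with $\Omega^i$ in degree $-i$. Consider the chart of a cone $\sigma\supset\sigma(v)$. Up to a finite group, it has affine coordinates $z_a$ for $a\in\sigma[1]\setminus\sigma(v)[1]$, together with torus coordinates. Choose $\chi_a\in M_\QQ$ dual to the generators $a\in\sigma[1]$. On the chart, our complex is the Koszul complex of the functions $\chi_az_a$ together with a basis of $\sigma^\perp$. This is a regular sequence, so the complex resolves
\[
\cO_{\X_v}[\chi_a:a\in\sigma[1]]\big/\bigl(\chi_az_a:a\in\sigma[1]\setminus\sigma(v)[1]\bigr).
\]
The classes of $\chi_a$ glue to a global section $u_a$, which vanishes on the charts with $a\notin\sigma[1]$. Decomposing by monomials in the $u_a$, we see that the resolved sheaf is
\begin{equation}\label{e:sheaf}
\bigoplus_n\cO_{V(\sigma(n))}\,\phi_n ,
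\end{equation}
where $n$ has box part $v$. The fan of $V(\sigma(n))$ has convex support, namely the image of $C$. Hence its structure sheaf has no higher cohomology \cite[Theorem 9.2.3]{CLS}. Its sections are spanned by the $x^m$ with $m\in C^\vee\cap M$ and $\langle m,n\rangle=0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:cartan}}

\noindent\emph{Step 1: the isomorphism.}
Filter $\cD$ by the total degree minus $(j-i)$. The three brackets in \eqref{e:three} raise this quantity by $0$, $1$ and $2$, and the filtration is finite in each total degree. The first page of the spectral sequence is $\cE\otimes\ext M_\CC$, and its differential is induced by the second bracket. By Lemma \ref{l:zero}, this page occupies a single row. Its cohomology is therefore canonically isomorphic to $H^*(\cD)=H^*(\X_v,W)$, with no extension problem.

Sum over $v$. The first page becomes the complex $L^{\mathrm{full}}$ which is defined like $L$, but with $m$ ranging over $C^\vee\cap M$. We claim that $L\subset L^{\mathrm{full}}$ is a quasi-isomorphism. Choose $\nu_1,\dots,\nu_r\in N$ such that $\check C$ is defined by the inequalities $\langle m,\nu_t\rangle\ge0$. Let $L_t\subset L^{\mathrm{full}}$ be the subcomplex on which the first $t$ inequalities hold. On $L_{t-1}/L_t$ we have
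\[
D_L\iota_{\nu_t}+\iota_{\nu_t}D_L=\langle m,\nu_t\rangle+\sum_b\langle b,\nu_t\rangle f_bx^b .
\]
The first term is a negative integer, and the second term strictly increases this integer. The operator is thus invertible on the quotient, which is therefore acyclic. This proves the claim. The operator $\theta_b+\theta_b(W)$ commutes with $\dd_W$ and the $\jmath_l$, and preserves bidegrees, so (1) follows.

\smallskip\noindent\emph{Step 2: correspondences.}
Equivariant Chow groups are generated over $\Sym M_\CC$ by invariant subvarieties \cite[Theorem 2.1]{Br}; we apply this to coarse spaces. An element $\chi\in M$ acts on $L$ null-homotopically, with homotopy $\chi\wedge$. It therefore suffices to prove (2) for the class of an invariant integral substack $Z\subset\X_v\times_{X_0}\X_{v'}$.

Take an equivariant resolution of $Z$, and let $\Phi=p_{2*}p_1^*$. This is a map from smooth forms on $\X_v$ to currents on $\X_{v'}$. It preserves weights and $j-i$, and it commutes with $\partial$, $\bar\partial$ and the $\jmath_l$. Since $p_1$ and $p_2$ agree over $X_0$, it also commutes with every $x^m$ and with $\dd W$. Thus $\Phi$ induces a map between the spectral sequences of Step 1. Its action on twisted cohomology is induced by its action on $\cE$. By Lemma \ref{l:zero}, the weight $m$ part of $\cE$ is $x^m\cE_0$, where $\cE_0$ is the weight zero part. The action on $\cE$ is therefore determined by the action on $\cE_0$.

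It remains to identify the latter. The weight zero part of $\cC\otimes\Sym M_\CC$ is the ordinary Cartan model for $H^*_T(\X_v)$. Its differential is
\[
\Bigl(\bar\partial-\sum\chi_l\jmath_l\Bigr)+\Bigl(\partial+\sum\chi_l\bar\jmath_l\Bigr),
\]
where $\bar\jmath_l$ is contraction with the conjugate vector field. The two brackets change $j-i$ by $1$ and $-1$. The same one-row argument gives $\cE_0\cong H^*_T(\X_v)\otimes\Bbbk$, naturally in $\Phi$. This isomorphism matches the two meanings of $\phi_n$, because both restrict to the same polynomial on each torus orbit. On the Cartan model, $\Phi$ is the equivariant correspondence $[Z]$. This proves (2).

\smallskip\noindent\emph{Step 3: the irregular Hodge filtration.}
Put $Q=\Conv(B\cup0)$ and $g(n)=-\min_{m\in Q}\langle m,n\rangle$. The function $g$ is convex and vanishes on $C$. Complete $\Sigma$ to a projective fan, intersect with the normal fan of $Q$, and take a projective triangulation without new rays. The cones of $\Sigma$ are unchanged. We obtain a toric compactification $\overline\X$ of $\X$ which is nondegenerate for the generic potential $W$. Its pole divisor $P$ is the nef divisor defined by $g$.

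Repeat the construction of $\cD$ with the \v Cech complex of $\Omega^\bullet(\log D_\infty)(*P)$ on the closure of $\X_v$. Extend Yu's filtration to $\cD$ by giving $\chi_l$ and $\epsilon_l$ level one. Then $\dd_K$ and $\sum\epsilon_l\jmath_l$ preserve the filtration, and $F^\lambda\cD\to F^\lambda\cC$ is a quasi-isomorphism.

The local calculation in Lemma \ref{l:zero} changes in only one way: a boundary coordinate contributes $\chi_a$ to the regular sequence, in place of $\chi_az_a$. The resolved sheaf is again \eqref{e:sheaf}, with each $V(\sigma(n))$ replaced by its closure. After restoring the age shift, the contribution of $\phi_n\otimes\ext^pM_\CC$ to the first page of $F^\lambda\cD$ is
\[
H^*\bigl(\overline{V(\sigma(n))},\cO(\lfloor cP\rfloor)\bigr),\qquad c=|n|+p-\lambda,
\]
if $c\ge0$, and zero otherwise. The higher cohomology vanishes by Demazure vanishing for nef $\QQ$-divisors \cite[Theorem 9.3.5]{CLS}. The sections are spanned by the $x^m$ with $m\in cQ\cap M$ and $\langle m,n\rangle=0$. The condition $m\in cQ$ says that $m\in\check C$ and $|m|\le c$. Hence the first page is $F^\lambda L$. Restriction to $\X$ induces its inclusion into $L^{\mathrm{full}}$, which proves (3). \qed

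\section{A proof of the mirror theorem}\label{s:proof}

We now identify the complex $K$ with a trivial deformation of $L$, using the equivariant toric mirror theorem.

\subsection{The equivariant mirror isomorphism}
Suppose $\omega=0$. Let $\mathcal M$ be the free $\CC[[\sP]]$-module with basis $[n]$, $n\in N\cap C$. Define $x_a$, $\Psi_a$ and $\nabla_a$ on it as in Section \ref{s:complex}. In the next statement we use the grading with $\deg\phi_n=|n|$, $\deg z=1$ and $\deg q^\delta=|\delta|$.

\begin{theorem}[{\cite[\S4, Theorem 4.28]{CCIT}}]\label{t:CCIT}
There are a class $\tau'\in H_T[[\sP]]$ which vanishes at the origin, and elements $\Theta_n\in H_T[z][[\sP]]$ which are homogeneous of degree $|n|$, with the following properties.
\begin{enumerate}
\item We have $I_n=\mathsf M(\tau',z)\Theta_n$, where $\mathsf M$ is the fundamental solution
\[
\mathsf M(\tau',z)\alpha=\alpha+\sum_{\beta,j}\frac{q^\beta}{j!}\,\ev_{2*}\Bigl(\frac{\ev_1^*\alpha\prod_{i=3}^{j+2}\ev_i^*\tau'}{z-\psi_2}\cap[\overline{\mathcal M}_{0,j+2}(\X,\beta)]^{\mathrm{vir}}\Bigr)
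\]
and $\psi_2$ is the cotangent class at the second marking.
\item The linear map $[n]\mapsto\Theta_n$ intertwines $z(\theta_a+\Psi_a)+x_a$ with the equivariant operator $z\theta_a+(u_a+\theta_a\tau')\star_{\tau'}$, for every $a\in A$.
\end{enumerate}
\end{theorem}

In the notation of \cite{CCIT}, the unfolding set is $A\setminus\Sigma[1]$, our $[n]$ is their $w_n$, and $I_n$ is its image under their localization map. We have substituted $Q^\beta=q^\beta$, $y_a=1$ for $a\in\Sigma[1]$, and $y_a=q^{e_a-\Psi(a)}$ otherwise. They assume that $C$ has full dimension. In general $\X$ is the product of such a stack with a torus, and the statement is unchanged.

Let $J_m\subset\mathcal M$ be the span of the $[n]$ with $\langle m,n\rangle>0$.

\begin{lemma}\label{l:theta}
We have $\tau'=\tau$. The formula $\Theta[n]=\Theta_n|_{z=1}$ defines an isomorphism $\Theta:\mathcal M\to H_T\otimes\CC[[\sP]]$. Both $\Theta$ and its inverse preserve the filtration by $|n|$, the grading by $N/\langle A\rangle$, and every $J_m$.
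\end{lemma}
\begin{proof}
By \eqref{e:nef} and homogeneity, $\Theta_n$ is a polynomial in $z$ involving only the $\phi_{n'}$ with $|n'|\le|n|$. In particular $\Theta$ is well defined and filtered, and $\Theta_0$ is a scalar.

The term of $I_0$ indexed by $\kappa$ has order at most $-\sum\lceil\kappa_a\rceil-\#\{a\mid\kappa_a\in\ZZ_{<0}\}$ in $z$. For a nonzero term we have $\sum\kappa_a\ge0$, so this order is negative unless $\kappa=0$. On the other hand, $\mathsf M(\tau',z)1=1+\tau'/z+O(z^{-2})$. Hence $\Theta_0=1$ and $\tau'=\tau$.

Suppose $\langle m,n\rangle>0$. For each $\kappa$ in \eqref{e:I} we have $\sum\kappa_a\langle m,a\rangle<0$. So there is an $a$ with $\kappa_a<0$ and $\langle m,a\rangle>0$, and necessarily $a\in\Sigma[1]$. If $\kappa_a$ is an integer, the term is divisible by $u_a$. Otherwise $a$ is a generator of $\sigma(v(\kappa))$. In both cases the term lies in $J_m$. The operator $\mathsf M$ is a series of correspondences with constant term the identity, so $\mathsf M^{-1}$ preserves $J_m$. Therefore $\Theta_n\in J_m$. The same argument applies to the grading, because $v(\kappa)\equiv n$ modulo $\langle A\rangle$.

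At the origin $\mathsf M$ is the identity, and only $\kappa=-\Psi(n)$ contributes to $I_n$. There $\Theta[n]$ equals $\phi_n$ plus terms of lower degree. Thus $\Theta$ is invertible on each step of the filtration, and on its intersection with $J_m$, since these are free of finite rank.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Suppose first that $\omega=0$. Put $[m]=q^{\Psi(m)-s(m)}x^m$, and let $L_\cO\subset L$ be the $\cO$-span of the spaces $\phi_n[m]\otimes\ext M_\CC$. We have
\[
f_bx^b[m]=q^{e_b+\Psi(m)-\Psi(m+b)}[m+b].
\]
Thus $L_\cO$ is a subcomplex, and $f_bx^b$ acts by the formula that defines $x_b$. Put $\nabla_b=\theta_b+\Psi_b+x_b$ in the basis $\phi_n[m]$. A direct substitution shows that the operator in Proposition \ref{p:cartan}(1) is
\[
\nabla_b-\sum_{b'\in B}s_b(b')\nabla_{b'},
\]
where $s_b$ is the $b$-th coordinate of $s$. Extend $s_b$ to an element $\nu\in N_\QQ$. The sum is then $D_L\iota_\nu+\iota_\nu D_L$. Hence $\nabla_b$ induces $\nabla^{\mathrm{GM}}_b$ on cohomology.

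Next, write
\[
K\otimes_RS=\bigoplus_{m\in\check C\cap M}(\mathcal M/J_m)\otimes_{\CC[[\sP]]}S\,[m]\otimes\ext M_\CC .
\]
Let $\chi\in M$ act on $\mathcal M$ by $\sum_a\langle\chi,a\rangle\nabla_a$. The differential $D$ is then given by the same formula as $D_L$. We have $\sum\langle\chi,a\rangle\theta_a=0$ and $\sum\langle\chi,a\rangle u_a=\chi$. So Theorem \ref{t:CCIT}(2) shows that $\Theta$ commutes with $\chi$. By Lemma \ref{l:theta}, applying $\Theta$ to each summand gives an isomorphism of complexes
\begin{equation}\label{e:KL}
K\otimes_RS\ \xrightarrow{\ \sim\ }\ L_\cO\otimes_\cO S .
\end{equation}
It commutes with the $\nabla_b$. It carries $\nabla_a$ to $\theta_a+(u_a+\theta_a\tau)\star_\tau$, acting on the quotients $H_T/J_m$. The coefficients of this operator preserve $L_\cO$. By Proposition \ref{p:cartan}(2), it induces the quantum connection \eqref{e:qc}.

An element of $L$ of degree $k=2|n|+p$ and level $\lambda=|n|+p-|m|$ satisfies
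\[
|n|+\frac p2=\frac k2,\qquad |m|+\frac{d-p}2=\frac{k+d}2-\lambda .
\]
By Lemma \ref{l:theta} and Proposition \ref{p:cartan}(3), the isomorphism \eqref{e:KL} therefore takes the two filtrations of $K$ to those that induce \eqref{e:filt}.

The same construction, with $\Theta$ specialized to the origin of $\sP$, identifies $L_\cO$ with a base change of $K_\fm$. Hence Proposition \ref{p:free} applies to $L_\cO$. It shows that $\cH=H(L_\cO)$ is a free lattice in $H(L)$, with nilpotent residues and a basis adapted to both filtrations. This proves (1). It also shows that \eqref{e:KL} induces
\begin{equation}\label{e:final}
\bigl(H(K_\fm)\otimes S,\ \nabla_a,\ \nabla_b,\ \sA,\ \sB\bigr)\cong\bigl(\cH\otimes_\cO S,\ \nabla^{\mathrm{qu}}_a,\ \nabla^{\mathrm{GM}}_b,\ \sA,\ \sB\bigr).
\end{equation}
All of these maps respect the grading by $N/\langle A\rangle\oplus M/\langle B\rangle$.

Now let $\omega$ be arbitrary. The complex $K$ is the direct sum over $\gamma\in G$ of the parts with $\eta\in\Lambda_\gamma$. Each part is the summand indexed by $\Lambda_\gamma$ in the complex of the untwisted datum with lattice $N_\gamma$. Apply the preceding argument to each $\X^\gamma$, keep that summand, and add. By \eqref{e:state}, we obtain (1) and \eqref{e:final} in general.

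Applying \eqref{e:final} also to the dual datum, and using Lemma \ref{l:sym}, gives (2).

For (3), take the module $H(K_\fm)$. After inverting the monomials of $R$, the elements $q^\delta[\eta]$ are exactly the monomials $y^\zeta$ with $\zeta\in\frac1\ell\ZZ^{A\sqcup B}$ and $\sum\zeta_\rho\rho\in\Lambda^+$. Neither this description, nor \eqref{e:y}, nor the functions $|n|$ and $|m|$ depend on the fans. \qed

\section{Mirror symmetry for Calabi--Yau orbifolds and double covers}\label{s:CY}

We apply the main theorem to nef partitions. Let $N'$ and $M'$ be dual lattices of rank $e$. Let $\Delta_1,\dots,\Delta_k\subset N'_\RR$ and $\check\Delta_1,\dots,\check\Delta_k\subset M'_\RR$ be dual nef partitions. The cones spanned by the $\Delta_i\times e_i$ and by the $\check\Delta_i\times e_i^*$ are dual to each other \cite{BB2}.

\subsection{Complete intersections with discrete torsion}
Choose sets $A_i\subset\Delta_i\cap N'$ and $B_i\subset\check\Delta_i\cap M'$ which contain the vertices and the origin. Choose a projective simplicial refinement of the face fan of $\Conv(\bigcup\Delta_i)$ with generators in $\bigcup A_i$, and similarly on the dual side. Let $\mathcal T$ be the toric stack of the first fan. Generic combinations of the monomials in $B_i$ are sections $s_i$ of line bundles $\cO(E_i)$ on $\mathcal T$. They cut out a Calabi--Yau orbifold $\Y$ of dimension $e-k$.

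Let $\omega$ be an alternating form on $N'/\langle A_1,\dots,A_k\rangle$. Define $h^{p,q}_\orb(\Y;\omega)$ as in \eqref{e:state}, using ordinary cohomology. The $A_i$ lie in $N'_\omega$. Hence the same polytopes are dual nef partitions for the lattice $N'_\omega$ and its dual $\check N'$. Let $\check\Y$ be the complete intersection with monomials $A_i$ in the toric stack for $\check N'$. It carries the form $\check\omega$ of Lemma \ref{l:dual}.

\begin{theorem}\label{t:CY}
For all $p,q$ we have $h_\orb^{p,q}(\Y;\omega)=h^{e-k-p,q}_\orb(\check\Y;\check\omega)$.
\end{theorem}
\begin{proof}
Take $N=N'\oplus\ZZ^k$, $A=\bigcup A_i\times e_i$ and $B=\bigcup B_i\times e_i^*$, and pull $\omega$ back to $N$. Let $\X=\operatorname{Tot}(\bigoplus\cO(-E_i))$, with potential $W=\sum t_is_i$, and choose $\check\Sigma$ in the same way. This is a Clarke datum of rank $e+k$, and its dual is attached in the same manner to $(\check\Y,\check\omega)$. By Corollary \ref{c:numbers}, it suffices to prove that
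\[
h_\orb^{p+k,q+k}(\X,W;\omega)=h^{p,q}_\orb(\Y;\omega).
\]
By \eqref{e:state}, we may assume $\omega=0$, provided that we work sector by sector and equivariantly. The $E_i$ are Cartier on the coarse space, so $\X$ and $\mathcal T$ have the same sectors and ages. The linear systems are base point free, so the $s_i$ cut out the sector $\Y_v$ transversally.

Here $\check C=C^\vee$, and $|m|$ is the weight of $x^m$ under scaling of the fibers. The leading part of $D_L$ is therefore obtained by deleting $m\wedge$. Taking leading parts in Proposition \ref{p:free} shows that its cohomology computes the irregular Hodge numbers. Step 1 in the proof of Proposition \ref{p:cartan}, with $\partial$ deleted, identifies this cohomology with the hypercohomology of $(\Omega^\bullet_{\X_v},\dd W\wedge)$. Before the age shift, the level becomes the form degree minus the fiber weight.

Locally $\dd W=\sum s_i\,\dd t_i+t_i\,\dd s_i$ is a Koszul differential. Its cohomology sheaves are $\Omega^p_{\Y_v}\wedge\prod_i(\dd t_i\wedge\dd s_i)$, in form degree $p+2k$ and fiber weight $k$. The part of level $p+k$ is thus equivariantly quasi-isomorphic to $\Omega^p_{\Y_v}[-p-2k]$. This gives the required identity.
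\end{proof}

\begin{example}
The group $\Gamma=\{x\in\mathbb F_5^5\mid\sum x_i=0\}/\langle(1,\dots,1)\rangle$ acts on the Dwork quintic $Y$. The dot product identifies it with its character group. Up to scaling and permutation, a nonzero element has one of three types, represented by
\[
\mathrm I:(0,0,0,1,4),\qquad\mathrm{II}:(0,1,1,4,4),\qquad\mathrm{III}:(0,1,2,3,4).
\]
For $g\ne0$, let $\omega$ be a nonzero alternating form on $g^\perp\cong\mathbb F_5^2$. The mirror of $([Y/g^\perp],\omega)$ is $[Y/\Gamma]$, with a form whose radical is $\langle g\rangle$. Without discrete torsion it would be $[Y/\langle g\rangle]$. The pairs $(h^{1,1},h^{2,1})$ are as follows.
\[
\begin{array}{c|c|c|c}
\text{type of }g&[Y/g^\perp]&([Y/g^\perp],\omega)&([Y/\Gamma],\check\omega)\\\hline
\mathrm I&(49,5)&(7,23)&(23,7)\\
\mathrm{II}&(17,21)&(9,13)&(13,9)\\
\mathrm{III}&(21,1)&(21,1)&(1,21)
\end{array}
\]
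The last two columns can be checked independently. The space $H^{2,1}(Y)$ contains the trivial character and each character of type I or II once. An element $\gamma$ of type I fixes a plane quintic, whose $H^1$ contains each type II character in $\gamma^\perp$ once. An element $\gamma$ of type II fixes ten points, and the nontrivial characters in their $H^0$ are the type I elements of $\gamma^\perp$, once each. Elements of type III act freely. At the Fermat point these models lie in the class considered in \cite{KS}. Theorem \ref{t:CY} applies to arbitrary polytopes.
\end{example}

\subsection{Double covers}
Suppose now that both nef partitions have smooth projective crepant toric models $T_\Delta$ and $T_{\check\Delta}$, and let $A_i$, $B_i$ consist of all lattice points. Let $\widetilde T_\Delta\to T_\Delta$ be the double cover branched along the toric boundary and the hypersurfaces $\{s_i=0\}$, as in \cite{HLLY}. Superscripts $\pm$ denote the eigenspaces of the covering involution.

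\begin{corollary}\label{c:HLLY}
We have $h^{p,q}(\widetilde T_\Delta)^{\pm}=h^{e-p,q}(\widetilde T_{\check\Delta})^{\mp}$. In particular $h^{p,q}(\widetilde T_\Delta)=h^{e-p,q}(\widetilde T_{\check\Delta})$, which is \cite[Theorem 1.5(2)]{HL2}.
\end{corollary}
\begin{proof}
Take $A=\bigcup A_i\times e_i$, $B=\bigcup B_i\times2e_i^*$ and $\omega=0$. Then $\Lambda/\langle A,B\rangle=(\ZZ/2)^k$. Consider the class of $v=\sum e_i^*$.

The variety $\X$ is $\operatorname{Tot}(\bigoplus\cO(-E_i))$, with the fiberwise quadratic potential of \cite{HL2}. Our summand is the part on which each of the $k$ fiber involutions acts by $-1$. The eigenspace decomposition in \cite[Theorem 1.3 and \S2]{HL2} identifies it with $H^*(\widetilde T_\Delta)^-$, with both Hodge indices increased by $k/2$.

The stack $\check\X$ is a square root stack along $k$ zero sections. The only box element in our class is $v$. Its sector has coarse space $T_{\check\Delta}$ and age $k/2$, and $\check W$ vanishes on it. Corollary \ref{c:numbers}, with $d=e+k$, gives
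\[
h^{p,q}(\widetilde T_\Delta)^-=h^{e-p,q}(T_{\check\Delta})=h^{e-p,q}(\widetilde T_{\check\Delta})^+ .
\]
Exchanging the two nef partitions gives the other identity.
\end{proof}

\end{document}
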